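# Cutting continua: a boundary criterion for cocompact cubulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergeron and Wise proved that a hyperbolic group is cocompactly cubulated if every pair of boundary points is separated by a quasiconvex wall. We show that it suffices to cut every nondegenerate continuum in the boundary. We then extend this criterion, with its proper and cocompact conclusion, to relatively hyperbolic groups whose peripheral subgroups have virtually special cubulations. No wall is assumed to cut a peripheral subgroup. This characterizes the virtually compact special relatively hyperbolic groups.

## 1. Introduction

Throughout, $G$ is finitely generated and hyperbolic relative to a finite family $\mathcal P$ of infinite proper subgroups. We write $\partial G$ for the Bowditch boundary and $G_p$ for the stabilizer of a parabolic point $p$. When $\mathcal P=\emptyset$, $G$ is hyperbolic and $\partial G$ is its Gromov boundary. An action is *geometric* if it is proper and cocompact. A *continuum* is a compact connected set with more than one point. An $H$-set is *$H$-finite* if it has finitely many orbits.

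If $f$ is a $\{\pm1\}$-valued function on the vertices of a graph, an *$f$-edge* is an edge along which $f$ changes sign. Let $S(f)$ be the set of endpoints of $f$-edges. A *wall* is a pair $(f,H)$, where $f:G\to\{\pm1\}$, the subgroup $H$ preserves $f$ up to sign, and the $f$-edges of the Cayley graph form an $H$-finite set. The wall is

- *quasiconvex* if $H$ is relatively quasiconvex;
- *full* if each $H\cap G_p$ is finite or has finite index in $G_p$;
- *peripherally separable* if each $H\cap G_p$ is separable in $G_p$.

For $\xi\in\partial G$ outside the limit set $\Lambda H$, write $f(\xi)=\pm1$ if $f$ has that value near $\xi$. The wall *separates* $u,v\in\partial G$ if $f(u)$ and $f(v)$ are defined and opposite. It *cuts* a set if it separates two of its points.

### Previous results

Bergeron and Wise [BW, Theorem 1.4] proved that a hyperbolic group acts geometrically on a CAT(0) cube complex if any two boundary points are separated by a quasiconvex wall. (The published version speaks of "$H$-distinct components" of $\partial G\setminus\Lambda H$; see also the recent formulation in [HM].) By Agol [A], the group is then virtually compact special. Groves and Manning [GM23] extended Agol's theorem to improper actions.

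For relatively hyperbolic groups, the known boundary criteria have weaker conclusions.

- The relative criterion of [BW] assumes in addition that walls of $G$ properly cubulate each peripheral subgroup. It gives a proper action, which in general is only relatively cocompact [HrW].
- Einstein and Groves [EG], with the refinement in [EKN], use full walls and no such assumption. They obtain a *relatively geometric* action: it is cocompact, peripheral subgroups are elliptic, and infinite cell stabilizers have finite index in peripheral conjugates. When there are peripheral subgroups, this action is improper.
- Reyes [R] and Groves–Manning [GM22] prove virtual specialness once a suitable geometric action is given.

Geometric actions have been constructed for particular families, including cusped hyperbolic 3-manifold groups (see [CF]) and small cancellation quotients of free products [MS].

### New results

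**Theorem A.** *A hyperbolic group acts geometrically on a CAT(0) cube complex if and only if every continuum in its boundary is cut by a quasiconvex wall.*

This asks much less of a family of walls than [BW] does. For example, the lifts of one essential simple closed curve on a closed hyperbolic surface cut every continuum, but leave uncountably many pairs unseparated. Accordingly, the cubulation in the conclusion uses new walls.

**Theorem B.** *Suppose each $P\in\mathcal P$ is virtually compact special. The following are equivalent.*

*(a) $G$ is virtually compact special.*

*(b) Any two distinct points of $\partial G$ are separated by a full quasiconvex wall.*

*(c) Every continuum in $\partial G$ is cut by a peripherally separable quasiconvex wall.*

*(d) $G$ has arbitrarily long Dehn fillings, with finite peripheral quotients, that are virtually compact special.*

*If these hold and each $P$ acts geometrically and virtually specially on a CAT(0) cube complex, then so does $G$ itself.*

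Condition (a) forces the hypothesis on $\mathcal P$, by [SW]. So Theorem B characterizes all virtually compact special relatively hyperbolic groups. If the peripheral subgroups are virtually abelian, every wall is peripherally separable.

**Corollary C.** *$G$ is virtually compact special in each of the following cases.*

1. *$G$ acts relatively geometrically on a CAT(0) cube complex, and each $P$ is virtually compact special.*
2. *$G$ splits as a finite graph of groups whose vertex groups are full, relatively quasiconvex and virtually compact special, and each $P$ is conjugate into a vertex group.*

The implication (a)⇒(d) is due to Einstein [E]. The core of Theorem A is a short deduction from [GM23]. The main work is (c)⇒(a) when $\mathcal P\neq\emptyset$. We push walls down to Dehn fillings with virtually free peripheral subgroups, where the continuum criterion applies. We build new walls there with prescribed behaviour, lift them, and decompose the lifts into walls compatible with the given peripheral cubulations.

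## 2. Preliminaries

### The cusped graph

Fix a finite generating set containing generators of each $P$, and let $X$ be the cusped graph of [GM08], with metric $d$. We identify graphs with their vertex sets.

The horoball $B_p$ at a parabolic point $p$ has vertex set $\Sigma_p\times\mathbb Z_{\ge0}$. Here $\Sigma_p\subset G$ is a peripheral coset, on which $G_p$ acts simply transitively. The second coordinate is the *depth*. Vertical edges join $(x,n)$ to $(x,n+1)$. Horizontal edges join $(x,n)$ to $(y,n)$ when $x,y$ are within $2^n$ in the word metric of the coset. Let $B_p^n$ be the part of $B_p$ of depth at least $n$.

The graph $X$ is locally finite and hyperbolic, with boundary $\partial G$. Fix an integer $\delta\ge1$ such that triangles, including ideal ones, are $\delta$-slim and Gromov products satisfy the $\delta$-inequality. Take $\delta$ large enough to work also for all sufficiently long fillings [GM21, §2]. The sets $B_p^n$ are convex for $n>\delta$ [GM08].

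Let $\operatorname{hull}(S)$ be the union of all geodesics between points of $S$. It is $2\delta$-quasiconvex. A subgroup $H$ is relatively quasiconvex exactly when $G\cap\operatorname{hull}(S)$ is $H$-finite for some nonempty $H$-finite $S\subset G$. In that case the hull of any $H$-finite subset of $X$ is $H$-finite in each bounded range of depths [Hr].

We use the following observation repeatedly.

**(E)** Let $f:X\to\{\pm1\}$, and let $Y\supset S(f)$ be $\lambda$-quasiconvex. Suppose a geodesic ray from a point of $Y$ to $\xi$ passes through $x$, with $d(x,Y)>\lambda+\delta$. Then $\xi\notin\Lambda Y$ and $f(\xi)=f(x)$.

Indeed, rays from $Y$ to $\Lambda Y$ stay within $\lambda+\delta$ of $Y$. The given ray misses $Y$ beyond $x$, as do geodesics between points near $\xi$.

A *saturated wall* is a triple $(f,H,Y)$ such that:

- $f:X\to\{\pm1\}$, and $Y\supset S(f)$ is quasiconvex;
- $H$ preserves $Y$, and preserves $f$ up to sign;
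- $Y=Y_0\cup\bigcup_{p\in Q}B_p^n$ for some $n$, where $Y_0$ and $Q$ are $H$-finite and $[G_p:H\cap G_p]<\infty$ for $p\in Q$.

Then $\Lambda Y=\Lambda H$, and the parabolic points in this set are those of $Q$. Hence $(f|_G,H)$ is a full quasiconvex wall.

If $H$ preserves $f$ up to sign, $H\le J\le G$ and $s\in G$, put
$$f^J(z)=f(s)\prod_{hH\in J/H}f(h^{-1}z)f(h^{-1}s),$$
provided that for each $z$ almost all factors equal $1$. Then $J$ preserves $f^J$ up to sign, and $S(f^J)\subset J\,S(f)$.

A set of edges in a connected graph is the set of $f$-edges of some $f$ exactly when every closed path crosses it an even number of times. The function $f$ is then unique up to sign.

A wall *cuts* $g\in G$ if, for some $x\in G$, we have $f(g^nx)=-f(g^{-m}x)$ for all large $m,n$. The number of distinct translates separating $g^{-n}x$ from $g^nx$ then tends to infinity. So $g$ has unbounded orbits in the cube complex dual to any finite union of orbits of walls containing this one.

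### Projections

For $x\in G$, choose equivariantly a nearest point $\operatorname{pr}_px\in\Sigma_p$. There are an integer $c$ and a function $c(r)$, depending only on $\delta$, such that the following hold for $x,y,z\in G$.

- **(P1)** $d(\operatorname{pr}_px,\operatorname{pr}_py)\le d(x,y)+c$.
- **(P2)** If $y\in\Sigma_p$, or if $d(\operatorname{pr}_px,\operatorname{pr}_py)>c$, every geodesic $[x,y]$ passes within $c$ of $\operatorname{pr}_px$. In the second case it meets $\Sigma_p$.
- **(P3)** If $z$ is within $r$ of $[x,y]$, then $\operatorname{pr}_pz$ is within $c(r)$ of $\operatorname{pr}_px$ or $\operatorname{pr}_py$.
- **(P4)** If $p\ne q$, then $\operatorname{diam}\operatorname{pr}_p\Sigma_q\le c$. Moreover, $d(\operatorname{pr}_px,\operatorname{pr}_p\Sigma_q)\le c$ or $d(\operatorname{pr}_qx,\operatorname{pr}_q\Sigma_p)\le c$.
- **(P5)** The word metric on $\Sigma_p$ is bounded by a function of $d$ and $\delta$.

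These are standard (compare [Si]). They follow from uniform quasiconvexity of horoballs and the fact that a geodesic between points of $\Sigma_p$ is deep in $B_p$ except near its ends.

**Lemma 2.1.** *Let $H$ be relatively quasiconvex and let $\Theta\subset G$ be nonempty and $H$-finite. Then $\operatorname{pr}_p\Theta$ is $(H\cap G_p)$-finite. If $H\cap G_p$ is infinite, then $\operatorname{hull}(\Theta)$ meets $\Sigma_p$.*

*Proof.* Fix $y\in\Sigma_p$. By (P2), $\operatorname{pr}_p\Theta$ lies within $c$ of $\operatorname{hull}(\Theta\cup Hy)$, hence in an $H$-finite subset of $G$. Points of $\Sigma_p$ in the same $H$-orbit differ by an element of $H\cap G_p$. This proves the first claim. If $H\cap G_p$ is infinite, so is $\operatorname{pr}_p\Theta$, and (P2) gives the second. ∎

### Dehn fillings

Normal subgroups $N_P\lhd P$ determine conjugates $N_p\lhd G_p$, which generate a normal subgroup $K$. Put $\bar G=G/K$ and $\bar X=K\backslash X$, and write $\pi$ for both quotient maps. Call the filling *$R$-long* if:

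- $K\cap G_p=N_p$ for all $p$;
- $\bar X$ is $\delta$-hyperbolic and, up to loops and multiple edges, is the cusped graph of $(\bar G,\{P/N_P\})$;
- whenever $1\ne k\in K$ moves a vertex $x$ by at most $R$, there is $p$ with $x\in B_p^R$ and $k\in N_p$.

Then $d(\pi x,\pi y)=d(x,y)$ whenever $x$ has depth less than $R$ and $d(x,y)\le R/2$. By [O, GM08] and [GM21, §2], a filling is $R$-long if the $N_P$ avoid a suitable finite set of nontrivial elements.

A statement holds for *sufficiently deep* fillings if it holds whenever each $N_P$ lies in a suitable finite-index subgroup of $P$. If the $P$ are residually finite, sufficiently deep fillings are $R$-long.

Call a filling *finite*, or *virtually free*, if every $P/N_P$ is so. Finite groups count as virtually free. For a long virtually free filling, $\bar G$ is hyperbolic, and $\partial\bar G$ will denote its Gromov boundary. We use two standard facts.

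- Quasiconvex subgroups of $\bar G$ are relatively quasiconvex, and full relatively quasiconvex subgroups are quasiconvex [Hr].
- The inclusion $\bar G\subset\bar X$ extends continuously to $\partial\bar G\to\partial\bar X$. The fibres with more than one point are limit sets of peripheral conjugates (see [T]), so they are totally disconnected.

### Cubical results

**(F1)** [Sa; GM23, Theorems A and D] A hyperbolic group acts cocompactly, with quasiconvex cell stabilizers, on the cube complex dual to finitely many orbits of quasiconvex walls. A hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually compact special cell stabilizers is virtually compact special.

**(F2)** [E, Theorem 2] If $G$ is virtually compact special, so are all its sufficiently deep finite fillings.

**(F3)** [SW; R, Theorem 1.2] If $G$ acts geometrically on a CAT(0) cube complex, each $P$ acts cocompactly on a convex subcomplex. If these peripheral actions are virtually special, so is the action of $G$.

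**(F4)** [R, Appendix; HW] For a virtually special geometric action, convex-cocompact subgroups and products of two such subgroups are separable. A compact nonpositively curved cube complex is virtually special if its hyperplane subgroups, and their products for crossing hyperplanes, are separable.

Here a subgroup $A$ is *convex-cocompact* if it acts cocompactly on a nonempty convex subcomplex. Taking cubical neighbourhoods shows that every $A$-finite set then lies in such a subcomplex. In particular, the property is invariant under commensurability.

## 3. Hyperbolic groups

**Proposition 3.1.** *If $\Gamma$ is hyperbolic and every continuum in $\partial\Gamma$ is cut by a quasiconvex wall, then $\Gamma$ is virtually compact special.*

*Proof.* There is $\epsilon>0$ such that any two distinct boundary points can be translated to lie at visual distance at least $\epsilon$. The continua of diameter at least $\epsilon$ form a compact space in the Hausdorff metric, and being cut by a given wall is an open condition. So finitely many orbits of walls cut every continuum.

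Let $A$ be a cell stabilizer in the dual complex. It is quasiconvex by (F1). Suppose $\Lambda A$ contains a continuum. Then one of the walls separates two points of $\Lambda A$. Fixed-point pairs of loxodromic elements of $A$ are dense in $\Lambda A\times\Lambda A$, so this wall cuts an element of $A$. This is impossible, since $A$ has bounded orbits.

Thus $\partial A=\Lambda A$ is totally disconnected, so $A$ is virtually free. Apply (F1). ∎

The next lemma produces walls with prescribed behaviour. It uses the canonical retraction of Haglund and Wise [HW], and is in the spirit of the bent hyperplanes of [FH].

**Lemma 3.2.** *Let $\Gamma$ be hyperbolic and virtually compact special, acting on a connected locally finite graph $\Omega$, freely and cofinitely on vertices. Let $E^+,E^-\subset\Omega$ have disjoint closures in $\Omega\cup\partial\Gamma$. Then there are a torsion-free quasiconvex subgroup $H$ and an $H$-invariant $f:\Omega\to\{\pm1\}$ such that $S(f)$ is $H$-finite and $f=\pm1$ on $E^\pm$.*

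*Proof.* Pass to finite index so that $\Gamma$ acts freely and cocompactly on a CAT(0) cube complex $Z$ with special quotient. Label each edge by the orbit of its hyperplane. After a further finite cover [HW], distinct edges at a vertex have distinct labels, and they span a square exactly when their labels cross in the quotient.

Let $\Lambda^\pm\subset\partial Z$ be the limit sets of $E^\pm$. Choose $\phi:Z\to\{\pm1\}$ equal to $\pm1$ near $\Lambda^\pm$. Let $Z_0$ be the cubical convex hull of $S(\phi)$ and a base vertex $b$. It lies within bounded distance of the union of geodesics between these points [SW], so its limit set misses $\Lambda^\pm$.

By compactness there is $t$ such that every geodesic ray $\rho$ from $b$ to $\Lambda^\pm$ satisfies
$$\phi(\rho(t))=\pm1,\qquad d_Z(\rho(t),Z_0)>\delta_Z,$$
where $\delta_Z$ is a hyperbolicity constant for $Z$. Let $B$ be a finite convex subcomplex containing the $t$-ball about $b$, and put $B_0=B\cap Z_0$.

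For a label $s$, let $\sigma_s$ be the involution of the vertices of $B$ that crosses the incident $s$-edge of $B$ if there is one, and otherwise does nothing. Convexity implies that $\sigma_s$ and $\sigma_{s'}$ commute when $s,s'$ cross. Define $r(z)\in B$ by applying to $b$ the involutions read along any path from $b$ to $z$.

The map $r$ is well defined, is the identity on $B$, and is invariant under a finite-index subgroup $\Gamma_1$. It maps each square to a square, edge or vertex by collapsing coordinate directions. Consequently:

1. an edge dual to a hyperplane crossing $B$ maps to an edge dual to that same hyperplane;
2. if $r^{-1}(B_0)$ contains three vertices of a square, it contains the fourth, so its components are convex.

Let $Y$ be the component containing $B_0$. Its stabilizer $H$ in $\Gamma_1$ acts cocompactly on $Y$, so $H$ is quasiconvex. All $(\phi\circ r)$-edges lie in $r^{-1}(B_0)$, and those in a given square lie in one component. Hence those in $Y$ are the $f$-edges of a function $f$, which we normalize to equal $\phi\circ r$ on $Y$. This function is $H$-invariant and equals $\phi$ on $B$.

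A hyperplane separating $\rho(t)$ from $Z_0$ crosses $B$ but not $B_0$. By (1) it does not cross $Y$. Thus $d_Z(\rho(t),Y)>\delta_Z$. By (E), $\Lambda^\pm$ misses $\Lambda H$ and $f=\pm1$ near $\Lambda^\pm$.

Pull $f$ back by an equivariant map $\Omega\to Z$. It has the required values on $E^+\cup E^-$ except on a finite subset $F$. Each $H$-orbit meets $E^+\cup E^-$ in a finite set. Since $H$ is residually finite, we may pass to finite index so that $hF$ misses $E^+\cup E^-$ for all $h\ne1$. Finally, reverse the sign of $f$ on $HF$. ∎

## 4. Pushing walls down to fillings

We first enlarge a wall to a saturated one. Enlarging subgroups along parabolic subgroups in this way is an idea from [MP].

**Lemma 4.1.** *If a peripherally separable quasiconvex wall $(f,H)$ separates non-parabolic points $u,v$, then so does a saturated wall.*

*Proof.* Put
$$\Theta=G\cap\operatorname{hull}(S(f)),\qquad Q=\{p:\Sigma_p\cap\Theta\ne\emptyset\},\qquad Y=\Theta\cup\bigcup_{p\in Q}B_p.$$
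The sets $\Theta$ and $Q$ are $H$-finite, and $Y$ is quasiconvex. Also $\Lambda Y=\Lambda H\cup Q$ misses $u,v$. Extend $f$ to $X$, constant on vertical rays. Then $S(f)\subset Y$.

Let $L>5c$. By Lemma 2.1, the elements $g\in G_p$ with $d(\operatorname{pr}_p\Theta,g\operatorname{pr}_p\Theta)\le L$ form finitely many double cosets of $H\cap G_p$. By separability, choose finite-index subgroups $M_p\le G_p$ containing $H\cap G_p$ and no other such element. Do this $H$-equivariantly for $p\in Q$, and let $J=\langle H,M_p:p\in Q\rangle$.

Each coset $hH\ne H$ in $J$ has the form $g_1\cdots g_mH$ with $g_i\in M_{q_i}$. Take $m$ minimal, so that $g_i\notin H$ and $q_i\ne q_{i+1}$. Put $h_0=1$, $h_i=g_1\cdots g_i$, $\Theta_i=h_i\Theta$ and $p_i=h_iq_i$, and abbreviate $\operatorname{pr}_{p_i}$ to $\operatorname{pr}_i$. Then $p_i\ne p_{i+1}$, the coset $\Sigma_{p_i}$ meets both $\Theta_{i-1}$ and $\Theta_i$, and $d(\operatorname{pr}_i\Theta_{i-1},\operatorname{pr}_i\Theta_i)>L$. We claim that
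$$\operatorname{pr}_i\Theta_m\text{ lies within }2c\text{ of }\operatorname{pr}_i\Theta_i,\qquad \operatorname{pr}_i\Theta_0\text{ lies within }2c\text{ of }\operatorname{pr}_i\Theta_{i-1}.\tag{1}$$

We prove the first statement by downward induction; the second is symmetric. The case $i=m$ is trivial. If it holds for $i+1$ and $z\in\Theta_m$, then
$$d(\operatorname{pr}_{i+1}z,\operatorname{pr}_{i+1}\Sigma_{p_i})\ge L-3c>c.$$
By (P4), $\operatorname{pr}_iz$ is within $c$ of $\operatorname{pr}_i\Sigma_{p_{i+1}}$, hence within $2c$ of $\operatorname{pr}_i\Theta_i$. This proves (1).

By (1) and (P2), a geodesic from $\Theta_0$ to $\Theta_m$ meets every $\Sigma_{p_i}\subset h_{i-1}Y\cap h_iY$. It is therefore covered by subsegments each having both ends in a single $h_iY$. Since every horoball in $JY$ meets $J\Theta$, the set $JY$ is $\lambda$-quasiconvex for some $\lambda$ independent of $L$.

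A finite path in the Cayley graph meets $h\Theta$ for only finitely many cosets $hH$. So $f^J$ is defined, using a base point $s\in\Theta$, and $(f^J,J,JY)$ is saturated.

By (1) with $i=1$, together with (P1) and (P4), the set $h\Theta$ and every horoball of $hY$ other than $B_{p_1}\subset Y$ are at distance at least $L-4c$ from $s$. So on any prescribed ball, $JY$ agrees with $Y$ and $f^J$ agrees with $f$ once $L$ is large. Choose points on rays $[s,u)$ and $[s,v)$ that are farther than $\lambda+\delta$ from $Y$ and have signs $f(u)$ and $f(v)$. For large $L$, (E) shows that $f^J$ separates $u,v$. ∎

The shortening argument in the next proof comes from [AGM].

**Lemma 4.2.** *Assume the $P$ are residually finite. Let $(f,H,Y)$ be saturated, with $f$ being $H$-invariant, $1\in Y$, and $Y$ being $\lambda$-quasiconvex. Given $r$, every sufficiently deep filling has the following properties.*

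1. *$\pi Y$ is $(\lambda+3\delta)$-quasiconvex.*
2. *$d(Y,kY)>r$ for all $k\in K\setminus H$.*
3. *There is a saturated wall $(\bar f,\pi H,\pi Y)$ in $\bar X$ with $\bar f\circ\pi=f$ on the $r$-ball about $1$.*

*Proof.* Let $Q$ be as in the definition of saturation. Choose $R>4r+20\delta$ so large that $B_p^R$ comes within $\lambda$ of $Y$ only for $p\in Q$. Take an $R$-long filling with $N_p\le H$ for all $p\in Q$.

Given $y,y'\in Y$, choose $k\in K\cap H$ minimizing $d(y,ky')$, and let $\gamma=[y,ky']$. We claim that $\pi\gamma$ is a $10\delta$-local geodesic. Otherwise there are $a,b$ in this order on $\gamma$, and $k'\in K$, with $d(a,k'b)<d(a,b)\le10\delta$. Then $k'$ moves $b$ by less than $20\delta$, so $b\in B_p^R$ and $k'\in N_p$ for some $p$. Hence $p\in Q$ and $k'\in H$. But $d(y,k'ky')<d(y,ky')$, contradicting minimality.

A $10\delta$-local geodesic is a $(7/3,2\delta)$-quasigeodesic, within Hausdorff distance $3\delta$ of any geodesic with the same ends [BH, III.H.1.13]. This proves (1).

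Suppose $d(y,k_1y')\le r$ with $k_1\in K$. Then $\gamma$ has length at most $3r+5\delta$, so $k_1k^{-1}$ moves $ky'\in Y$ by less than $R$. It is therefore trivial or lies in some $N_p$ with $p\in Q$. So $k_1\in H$, proving (2).

By (2), the function $f^{KH}$ with base point $1$ is defined and agrees with $f$ on the $r$-ball. Let $n\in N_p$ for any $p$, and join some $x\in B_p^R$ to $nx$ inside $B_p^R$. Let $k\in K$. If this path misses $kY$, then $f(k^{-1}x)=f(k^{-1}nx)$. If it meets $kY$, then $k^{-1}p\in Q$, so $k^{-1}nk\in H$ and the same equality holds. Thus $f^{KH}(nx)=f^{KH}(x)$.

Since $n$ preserves $f^{KH}$ up to sign, it preserves it exactly. These elements generate $K$, so $f^{KH}$ descends to the required $\bar f$. ∎

**Proposition 4.3.** *If the $P$ are residually finite and (c) holds, every sufficiently deep virtually free filling is virtually compact special.*

*Proof.* Otherwise there is a sequence of counterexamples $\bar G_n$ in which the $N_P$ eventually lie in every finite-index subgroup of $P$. By Proposition 3.1, $\partial\bar G_n$ contains a continuum $C_n'$ cut by no quasiconvex wall. Its image $C_n\subset\partial\bar X_n$ is a continuum, because the fibres are totally disconnected. Translate so that some geodesic joining two points of $C_n$ passes through $1$.

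Let $T_n$ be the union of all geodesic rays from $1$ to $C_n$. Rays to nearby points are close at any fixed time. Since $C_n$ is connected, the intersection of $T_n$ with each sphere about $1$ is $10\delta$-connected.

Each ball about $1$ in $X$ is identified with the corresponding ball in $\bar X_n$ for large $n$. After passing to a subsequence, $T_n$ eventually agrees on each ball with a set $T\subset X$. This set is a union of geodesic rays from $1$, and it contains a bi-infinite geodesic. Its limit set $C$ is connected: a partition of $C$ into two nonempty closed sets would split every large sphere of $T$ into two parts more than $10\delta$ apart. So $C$ is a continuum.

By (c), a wall cuts $C$. Nonempty open subsets of $C$ are uncountable, so the wall separates two non-parabolic points $u,v\in C$. By Lemma 4.1 a saturated wall $(f,H,Y)$ separates them. Pass to index at most two and add $H\cdot1$ to $Y$, so that Lemma 4.2 applies.

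Choose $x,y$ on rays in $T$ to $u,v$, with $f(x)\ne f(y)$ and both farther than $\lambda+4\delta$ from $Y$. Apply Lemma 4.2 with $r>2\max\{d(1,x),d(1,y)\}$. For large $n$, the points $\pi x,\pi y$ lie in $T_n$, have opposite $\bar f$-signs, and are farther than $\lambda+4\delta$ from $\pi Y$. By (E), $\bar f$ separates two points of $C_n$.

The group $\pi H$ is full and relatively quasiconvex, hence quasiconvex in $\bar G_n$. So a quasiconvex wall cuts $C_n'$, a contradiction. ∎

## 5. Lifting walls

Put $D=c+100\delta$. Every quasiconvex wall in a long filling can be lifted, however complicated it is, because hulls are uniformly quasiconvex.

**Lemma 5.1.** *Take a $10D$-long filling. Let $\bar f$ be a sign function on the vertices of $\bar X$ of depth at most $D$. Suppose $\bar f$ is invariant under a relatively quasiconvex subgroup $\bar H$, and $\bar S=S(\bar f)$ is $\bar H$-finite. Extend $\bar f$ to greater depths, constant on vertical rays.*

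*Let $\bar Y$ be the union of $\operatorname{hull}(\bar S)$ and all sets $B_p^D\subset\bar X$ meeting it. Let $Y$ be a $100\delta$-connected component of $\pi^{-1}\bar Y$, and let $H$ be its stabilizer in $\pi^{-1}\bar H$. Then:*

1. *$Y$ is $70\delta$-quasiconvex.*
2. *The $(\bar f\circ\pi)$-edges in $Y$ are the $f$-edges of a function $f$ on $X$, and $(f|_G,H)$ is a quasiconvex wall.*
3. *If $H\cap G_p$ is infinite, then $B_p^D\subset Y$. If $B_p^D\subset Y$, then $N_p\le H$.*
4. *If the filling is finite, $(f,H,Y)$ is saturated.*

*Proof.* The set $\bar Y$ is $4\delta$-quasiconvex and contains all $\bar f$-edges. A geodesic of length at most $200\delta$ with ends in $\pi^{-1}\bar Y$ lies within $4\delta$ of that set. Indeed, if one end has depth at least $D+200\delta$, the geodesic lies in some $B_p^D\subset\pi^{-1}\bar Y$. Otherwise it projects to a geodesic.

(1) Let $\gamma$ be a geodesic with ends in $Y$. Join its ends by a chain $(y_i)$ in $Y$ with steps at most $100\delta$. Choose the chain to minimize first $M=\max_i d(y_i,\gamma)$, and then the number of indices attaining $M$.

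Suppose $M>6\delta$ is attained at $y_i$. Then $d(y_{i-1},y_{i+1})>100\delta$, since otherwise we could delete $y_i$. Choose two vertices dividing $[y_{i-1},y_{i+1}]$ into three pieces of length between $33\delta$ and $67\delta$. By slimness of quadrilaterals, each is within $\max(2\delta,M-29\delta)$ of $\gamma$. Replace $y_i$ by points of $\pi^{-1}\bar Y$ within $4\delta$ of these two vertices. The new steps are at most $75\delta$, and the new points are at distance less than $M$ from $\gamma$. This contradicts minimality.

So $M\le6\delta$. Nearest points on $\gamma$ to consecutive $y_i$ are at most $112\delta$ apart, and therefore $\gamma$ lies within $62\delta$ of the chain.

(2) Closed paths in $X$ are generated by loops of length at most $20\delta$, and each such loop meets at most one component. So $f$ exists, and $H$ preserves it up to sign.

The vertices of $Y$ of depth less than $D$ map into $\operatorname{hull}(\bar S)$. They form an $H$-finite set, because an element of $\pi^{-1}\bar H$ taking one point of $Y$ into $Y$ belongs to $H$. Apart from end segments of bounded length, geodesics between points of $H$ lie within $72\delta<D$ of $Y$. Hence $G\cap\operatorname{hull}(H)$ is $H$-finite.

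(3) If $H\cap G_p$ is infinite, then $p\in\Lambda Y$. By (1), $Y$ meets $B_p^D$, and so contains it. If $B_p^D\subset Y$, then $N_p$ preserves both $B_p^D$ and $\pi^{-1}\bar Y$, hence $Y$.

(4) In a finite filling each level of each horoball of $\bar X$ is finite. So the vertices of $Y$ of depth at most $D$ form an $H$-finite set. Now use (3). ∎

**Proposition 5.2.** *Suppose some $10D$-long finite filling is virtually compact special. Then there are finitely many saturated walls whose translates separate all pairs of distinct points of $\partial G$.*

*Proof.* Translate a given pair so that it is joined by a geodesic $\gamma$ with $\gamma(0)=1$. The segment $\gamma[-100\delta,100\delta]$ projects to a geodesic, with ends $a^\pm$. Using Gromov products at $1$ in $\bar X$, put $\alpha^\pm(x)=(x\cdot a^\pm)$. Let $E^\pm$ be the set of vertices of depth at most $D$ with $\alpha^\pm\ge10\delta$.

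Since $(a^+\cdot a^-)=0$, products between $E^+$ and $E^-$ are at most $2\delta$. So these sets have disjoint closures in $\bar X\cup\partial\bar X$, and hence also in the compactification by $\partial\bar G$. Lemma 3.2 gives $\bar f$ equal to $\pm1$ on $E^\pm$. Form $\bar Y$ as in Lemma 5.1.

We have $\alpha^\pm\le11\delta$ on $\bar S$, and so $\alpha^\pm\le12\delta$ on its hull. Two points in the same $B_p^D$ have product at least $D-2\delta$. Hence $\alpha^\pm\le13\delta$ on $\bar Y$.

It follows that all sign changes of $\bar f\circ\pi$ on $\gamma[-100\delta,100\delta]$ occur in $\gamma[-13\delta,13\delta]$. Their number is odd, and they lie in a single component $Y$. Moreover, $d(\gamma(\pm100\delta),Y)\ge87\delta$. By Lemma 5.1 and (E), the associated saturated wall separates the ends of $\gamma$.

The construction depends only on $\gamma[-100\delta,100\delta]$, and there are finitely many such segments. ∎

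## 6. Cutting parabolic elements

Suppose each $P$ acts geometrically on a CAT(0) cube complex $V_P$. Then each $P$, and hence $G$, is finitely presented. By conjugation each $G_p$ acts on a complex $V_p$, and we choose a $G$-equivariant family of orbit maps $\Sigma_p\to V_p$.

Call a quasiconvex wall $(f,H)$ *good* if every $H\cap G_p$ is convex-cocompact on $V_p$. Full quasiconvex walls are good. Lifted walls need not be, since $N_p$ may be infinitely generated. We therefore decompose them.

Let $\ell\ge1$ bound the relator lengths in a presentation of $G$, and put $c_*=\ell+c+c(0)$.

**Lemma 6.1.** *Let $(f,H)$ be a quasiconvex wall and $\Theta=G\cap\operatorname{hull}(S(f))$. Suppose the sets $\operatorname{pr}_p\Theta$ are partitioned, $H$-equivariantly, so that for each $p$:*

- *distinct parts are more than $c_*$ apart;*
- *the stabilizer of each part in $H\cap G_p$ is convex-cocompact on $V_p$.*

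*Call $x,y\in\Theta$ equivalent if their projections lie in the same part for every $p$. Then there are finitely many $H$-orbits of classes, each $f$-edge lies in one class, and the $f$-edges in any class meeting $S(f)$ are the edges of a good wall.*

*Proof.* The set $\Theta$ is $H$-finite, so there are finitely many orbits of classes. By (P1), points of $\Theta$ at distance at most $\ell$ are equivalent. Thus the $f$-edges in a relator loop all lie in one class. The $f$-edges in a class $\Theta_0$ therefore define a function $f_0$.

Let $H_0$ be the stabilizer of $\Theta_0$ in $H$. Then $\Theta_0$ is $H_0$-finite. By (P3), $G\cap\operatorname{hull}(S(f_0))\subset\Theta_0$. So $(f_0,H_0)$ is a quasiconvex wall.

Finite groups are convex-cocompact, so suppose $H_0\cap G_p$ is infinite. It lies in the stabilizer $A\le H\cap G_p$ of the part containing $\operatorname{pr}_p\Theta_0$. By Lemma 2.1 there is $x\in\Theta_0\cap\Sigma_p$. For $a\in A$, the points $x$ and $ax$ have the same part at $p$. By (P4) they also have the same part at every $q\ne p$. Hence $a\in H_0$, and $H_0\cap G_p=A$. ∎

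An element *skewers* a hyperplane if some power maps one of its halfspaces properly into itself.

**Proposition 6.2.** *Assume (c), and suppose each $P$ acts freely on $V_P$ with compact special quotient. Fix $P\in\mathcal P$ and a hyperplane $\mathfrak a$ of $V_P$. There are finitely many good walls whose translates cut every $g\in P$ that skewers $\mathfrak a$.*

*Proof.* We may assume some element skewers $\mathfrak a$. Write $P=G_p=\Sigma_p$ and $A=\operatorname{Stab}_P(\mathfrak a)$. In this proof, *uniform* means independent of the filling.

*Step 1: the filling.* Let $\mathcal T$ be the tree dual to the $P$-orbit of $\mathfrak a$. For a finite-index normal subgroup $\dot P\lhd P$, let $N$ be generated by the vertex stabilizers of $\mathcal T$ in $\dot P$. Then $N\lhd P$. Since $N$ is generated by elliptic elements, $N\backslash\mathcal T$ is a tree. The group $P/N$ acts on it cocompactly with finite stabilizers, so is virtually free.

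Fill $P$ along $N$, and fill the other peripheral subgroups along finite-index subgroups. Take $\dot P$ and these subgroups deep enough that the filling is $10D$-long and, by Proposition 4.3, virtually compact special.

The sides of $\mathfrak a$ define a sign function on $P$ through the orbit map. Let $\Delta\subset P$ be the set of endpoints of its sign-changing edges. This set is $A$-finite, and $A$ is separable by (F4). So, by deepening $\dot P$, we can make the translates $n\Delta$ belonging to distinct hyperplanes $n\mathfrak a$, $n\in N$, as far apart as we wish. We take their separation large compared with $c_*$ and all the uniform constants below.

The set $\bar\Delta=\pi\Delta$ is finite, since $N\cap A$ has finite index in $A$. The two sides of the edge $N\mathfrak a$ of $N\backslash\mathcal T$ define $\varepsilon:P/N\to\{\pm1\}$. The $(\varepsilon\circ\pi)$-edges of $P$ are exactly the $N$-translates of the edges defining $\Delta$.

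*Step 2: a wall in $\bar G$.* Write $\operatorname{pr}$ for the projection $\bar G\to P/N$ in $\bar X$. By (P1) and (P5), the ends of every $(\varepsilon\circ\operatorname{pr})$-edge project within a uniform distance $c_0$ of $\bar\Delta$. Put
$$E^\pm=\{x\in\bar G:\ \varepsilon(\operatorname{pr}x)=\pm1,\ \ d(\operatorname{pr}x,\bar\Delta)>c_0+c\}.$$

These sets have disjoint closures in $\bar G\cup\partial\bar G$. For suppose $x_n\in E^+$ and $y_n\in E^-$ both converge to $\xi\in\partial\bar G$. A Cayley geodesic from $x_n$ to $y_n$ contains a point $z_n$ projecting within $c_0$ of $\bar\Delta$, and $z_n\to\xi$. By (P2), the $\bar X$-geodesics $[x_n,z_n]$ all meet a fixed bounded set. This is impossible, since their ends converge to the same point of $\partial\bar X$.

Lemma 3.2 gives a quasiconvex wall $(\bar f,\bar H)$ of $\bar G$, with $\bar H$ torsion-free and $\bar f=\pm1$ on $E^\pm$. Put $\bar S_0=S(\bar f)$. No edge joins $E^+$ to $E^-$, so $\operatorname{pr}\bar S_0$ lies uniformly close to $\bar\Delta$. On $P/N$, the functions $\bar f$ and $\varepsilon$ agree outside a uniform neighbourhood of $\bar\Delta$.

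Thus each $(\bar f\circ\pi)$-edge of $P$ lies uniformly close to exactly one of the translates $n\Delta$. Call those close to $\Delta$ *central*. If $g$ skewers $\mathfrak a$, let $\omega_g$ be a $g$-periodic path in $P$ through the powers of $g$. Its two ends leave every neighbourhood of $\Delta$, on opposite sides of $\mathfrak a$. Changing signs within a neighbourhood of $\Delta$ does not alter the parity of crossings, so
$$\omega_g\text{ crosses central edges a finite, odd number of times.}\tag{2}$$

*Step 3: the lift.* Extend $\bar f$ from $\bar G$ to $\bar X$, constant on vertical rays. The set $\bar S$ of Lemma 5.1 lies within $D+1$ of $\bar S_0$, so that lemma applies. Each sign-changing edge of $P$ has sign-changing copies at every depth of $B_p$. So all these edges lie in the single component $Y$ containing $B_p^D$. Let $(f,H)$ be the resulting wall of $G$, and put $\Theta=G\cap\operatorname{hull}(S(f))$.

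We have $H\cap P=N$. Indeed, $N\le H$ by Lemma 5.1(3). Conversely, $\pi(H\cap P)$ is torsion-free and acts freely on the finite nonempty set $\operatorname{pr}\bar S_0$, so it is trivial.

We claim that $\operatorname{pr}_p\Theta$ lies uniformly close to $N\Delta$. Let $x\in S(f)$. Applying (P2) to a geodesic from $x$ to $Y\cap P$ shows that $\operatorname{pr}_px$ is within $c+70\delta<D$ of $Y$. Its image is therefore uniformly close to $\operatorname{hull}(\bar S)$, and hence to $\operatorname{hull}(\bar S_0)$. By (P3) in $\bar X$, this image is uniformly close to $\operatorname{pr}\bar S_0$, and so to $\bar\Delta$. By (P5), $\operatorname{pr}_px$ is uniformly close to $N\Delta$. Finally, (P3) in $X$ extends this from $S(f)$ to $\Theta$.

*Step 4: the decomposition.* We define the partitions required by Lemma 6.1, for one point $q$ in each $H$-orbit of parabolic points.

- For $q=p$, partition $\operatorname{pr}_p\Theta$ according to the nearby translate $n\Delta$. The parts are more than $c_*$ apart, by the choice of $\dot P$. Their stabilizers $N\cap nAn^{-1}$ have finite index in hyperplane stabilizers, so are convex-cocompact.
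- If $q\notin Hp$ and $H\cap G_q$ is finite or has finite index in $G_q$, use a single part.
- In the remaining case, $N_q\le H$ by Lemma 5.1(3). So $N_q$ has infinite index in $G_q$, and $q\in Gp$. Let $\mathcal T_q$ be the corresponding translate of $\mathcal T$. For each pair of points of $\operatorname{pr}_q\Theta$ at distance at most $c_*$, including equal points, take the segment joining their images in $\mathcal T_q$. By Lemma 2.1, the union is an $(H\cap G_q)$-finite subforest. Partition $\operatorname{pr}_q\Theta$ according to its components.

In the last case, the preimage in $V_q$ of a component is convex. The stabilizer of the component acts cocompactly on this preimage, because $N_q\le H$ contains a finite-index subgroup of every vertex stabilizer of $\mathcal T_q$. So Lemma 6.1 applies, and gives finitely many orbits of good walls.

A class containing a central edge contains no noncentral $f$-edge of $P$, by the choice of partition at $p$. By (2), for each $g$ skewering $\mathfrak a$, the path $\omega_g$ crosses the edges of some class a finite, odd number of times. The wall of that class cuts $g$. ∎

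## 7. Proofs of the theorems

The following lemma is a variant of the relative cocompactness theorem of [HrW].

**Lemma 7.1.** *$G$ acts cocompactly on the cube complex dual to finitely many orbits of good walls.*

*Proof.* The group $H$ of a good wall is finitely generated, since it is relatively quasiconvex with finitely generated peripheral subgroups [Hr]. So $S(f)$ lies in a connected $H$-finite subgraph $\Theta$ of the Cayley graph. Choose one such subgraph for each orbit representative, and translate it. Walls whose subgraphs are disjoint do not cross.

Consider finitely many pairwise crossing walls, with subgraphs $\Theta_j$. We show that all $\Theta_j$ meet a ball of uniformly bounded radius in the Cayley graph. Their hulls are $2\delta$-quasiconvex and pairwise intersect. By the coarse Helly property of hyperbolic spaces, some $x\in X$ lies within $r=r(\delta)$ of all the hulls. If $x$ has depth at most $r$, relative quasiconvexity gives the required ball.

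Otherwise $x\in B_p^{r+1}$ for some $p$, and every hull meets $\Sigma_p$. There are finitely many $G$-orbits of pairs $(\Theta_j,p)$ with this property. By Lemma 2.1 and goodness, the image of $\operatorname{pr}_p\Theta_j$ in $V_p$ has a convex hull $W_j$ on which $H_j\cap G_p$ acts cocompactly. The $W_j$ pairwise intersect, because the $\Theta_j$ do. By the Helly property for convex subcomplexes, they share a vertex. A point of $\Sigma_p$ mapping near that vertex is uniformly close to every $\Theta_j$.

Only finitely many of the walls have subgraphs meeting a given ball. So pairwise crossing families have bounded size and fall into finitely many orbits. Maximal cubes correspond to maximal such families, so the action is cocompact. ∎

**Proof of Theorem B.** The $P$ are residually finite, so full walls are peripherally separable and (b)⇒(c). Proposition 4.3 gives (c)⇒(d), and Proposition 5.2 gives (d)⇒(b). Also (a)⇒(d) by (F2).

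Now assume (b), (c) and (d). By Proposition 4.3, choose a virtually compact special finite filling in which each $N_P$ acts freely on a CAT(0) cube complex $V_P$ with compact special quotient. Let $G'$ be the preimage of a torsion-free finite-index normal subgroup of $\bar G$. The maximal parabolic subgroups of $G'$ are the $N_p$. Restricting walls shows that $G'$ satisfies (b), and hence (c) and (d).

Apply Proposition 5.2 to $G'$. It gives finitely many orbits of good walls that separate all pairs of boundary points, and so cut every loxodromic element. Every nontrivial element of $N_p$ skewers a hyperplane of $V_p$, and there are finitely many orbits of these hyperplanes. So Proposition 6.2 gives finitely many further orbits of good walls cutting every infinite-order parabolic element.

Let $Z$ be the cube complex dual to all these walls. The action of $G'$ is cocompact by Lemma 7.1. Its cell stabilizers contain no element of infinite order. A subgroup without loxodromic elements is finite or parabolic, and the peripheral subgroups are virtually torsion-free. So the cell stabilizers are finite, and the action is geometric.

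By (F3), each peripheral subgroup acts cocompactly on a convex subcomplex $Z_p$. The hyperplane stabilizers of this action are commensurable with groups $H\cap G_p$ for good walls $(f,H)$. They are therefore convex-cocompact for the virtually special action on $V_p$. By (F4), they and their pairwise products are separable, and so the action on $Z_p$ is virtually special. By (F3), the action on $Z$ is virtually special. This proves (a).

Finally, suppose $P$ itself acts geometrically and virtually specially on $V_P$, and use these complexes above. Extend the walls from $G'$ to $G$ using a $G'$-equivariant retraction of sets $G\to G'$. They remain good, and their translates cut a power of every infinite-order element of $G$. The last two paragraphs now apply to $G$ and the $G$-translates of these walls, using torsion-free finite-index peripheral subgroups in (F4). ∎

**Proof of Theorem A.** This is Theorem B with $\mathcal P=\emptyset$, where the only filling is the identity, together with Agol's theorem [A]. ∎

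**Proof of Corollary C.** In both cases we verify (d).

(1) Let $Z$ be the given complex. For sufficiently deep fillings, $K\backslash Z$ is a CAT(0) cube complex [EG, Proposition 2.3]. If the filling is finite, the hyperbolic group $\bar G$ acts geometrically on it, and so is virtually compact special by [A].

(2) Each $P$ is conjugate to a peripheral subgroup of a vertex group, so is virtually compact special by [SW]. Take a sufficiently deep finite filling. The group $K$ is generated by elements that are elliptic in the Bass–Serre tree, so the quotient of that tree by $K$ is a tree. Its vertex stabilizers in $\bar G$ are the images of the vertex groups.

By [GM21, §§3–4], in a sufficiently deep filling the image of a full relatively quasiconvex subgroup is relatively quasiconvex and is isomorphic to the induced filling of that subgroup. So these stabilizers are quasiconvex and, by (F2), virtually compact special. The same holds for their intersections, which include the edge stabilizers. By (F1), $\bar G$ is virtually compact special. ∎

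## References

- [A] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [AGM] I. Agol, D. Groves, J. Manning, *Residual finiteness, QCERF and fillings of hyperbolic groups*, Geom. Topol. 13 (2009).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BW] N. Bergeron, D. Wise, *A boundary criterion for cubulation*, Amer. J. Math. 134 (2012).
- [CF] D. Cooper, D. Futer, *Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds*, Geom. Topol. 23 (2019).
- [E] E. Einstein, *Hierarchies for relatively hyperbolic virtually special groups*, Algebr. Geom. Topol. (2025); arXiv:1903.12284.
- [EG] E. Einstein, D. Groves, *Relative cubulations and groups with a 2-sphere boundary*, Compos. Math. 156 (2020).
- [EKN] E. Einstein, Suraj Krishna M S, T. Ng, *On the boundary criterion for relative cubulation: multi-ended parabolics*, arXiv:2409.14290.
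- [FH] E. Fioravanti, M. Hagen, *Deforming cubulations of hyperbolic groups*, J. Topol. 14 (2021).
- [GM08] D. Groves, J. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).
- [GM21] D. Groves, J. Manning, *Quasiconvexity and Dehn filling*, Amer. J. Math. 143 (2021).
- [GM22] D. Groves, J. Manning, *Specializing cubulated relatively hyperbolic groups*, J. Topol. 15 (2022).
- [GM23] D. Groves, J. Manning, *Hyperbolic groups acting improperly*, Geom. Topol. 27 (2023).
- [HM] M. Haulmark, J. Manning, *From cut sets to cube complexes*, arXiv:2603.20424.
- [Hr] G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010).
- [HrW] G. C. Hruska, D. Wise, *Finiteness properties of cubulated groups*, Compos. Math. 150 (2014).
- [HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
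- [MP] E. Martínez-Pedroza, *Combination of quasiconvex subgroups of relatively hyperbolic groups*, Groups Geom. Dyn. 3 (2009).
- [MS] A. Martin, M. Steenbock, *A combination theorem for cubulation in small cancellation theory over free products*, Ann. Inst. Fourier 67 (2017).
- [O] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).
- [R] E. Reyes, *On cubulated relatively hyperbolic groups*, Geom. Topol. 27 (2023).
- [Sa] M. Sageev, *Codimension-1 subgroups and splittings of groups*, J. Algebra 189 (1997).
- [Si] A. Sisto, *Projections and relative hyperbolicity*, Enseign. Math. 59 (2013).
- [SW] M. Sageev, D. Wise, *Cores for quasiconvex actions*, Proc. Amer. Math. Soc. 143 (2015).
- [T] H. C. Tran, *Relations between various boundaries of relatively hyperbolic groups*, Internat. J. Algebra Comput. 23 (2013).
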